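\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Which Logs Can Be Shaved?\\ A Disproof of Elliott's Large Sieve Conjecture, and Faster Sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The large sieve inequality with prime moduli controls how evenly a subset of $[N]$ is spread by the map $x\mapsto x\bmod p$, on average over the primes $p\le Q$. For $N\le Q^{2-\eps}$, Wolke (1971) proved that its constant is $O(Q^2\log\log Q/\log Q)$, and Elliott (1971) conjectured that the factor $\log\log Q$ can be removed. Jin and Xu [STOC'24] used Wolke's bound to compute sparse nonnegative convolutions in $O(t\log t)$ time, where $t$ is the output size. We show that the first bound cannot be improved, and that the second can be improved for sumsets.
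\begin{itemize}
\item \textbf{Large Sieve with Prime Moduli:} Elliott's conjecture is false. For all $N\le Q^{2-\eps}$ the best constant is $\Theta_\eps\big(\frac{Q^2}{\log Q}\log\log(16+N/Q)\big)$. For $N=\delta Q^2$, with $\delta>0$ fixed but arbitrarily small, restricting to primes gains no more than an absolute constant factor. Consequently the bound $O(N+Q^2/\log Q)$ holds only when $N=O(Q)$ or $N=\Omega(Q^2)$. The same is true for sets and for Dirichlet characters.
\item \textbf{Sumsets:} For sets $A,B$ of polynomially bounded integers, a Monte Carlo algorithm computes $A+B$ in expected time $t(\log t)^{5/8+o(1)}$ on the word RAM, where $t=|A+B|$. The saving comes from recent circuits for dense convolution over $\F_2$.
\end{itemize}
\end{abstract}

\section{Introduction}

Reduction modulo a random prime is the standard way to compress a sparse set of integers without disturbing addition. Its quality is measured by exponential sums. For complex numbers $a_0,\dots,a_{N-1}$, write $S(\alpha)=\sum_n a_ne(n\alpha)$, where $e(x)=\exp(2\pi\sqrt{-1}\,x)$. If $(a_n)$ is the indicator vector of a set $A$, then Parseval's identity gives
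\[
\sum_{h=1}^{p-1}|S(h/p)|^2=p\sum_{r=0}^{p-1}\Big(\big|\{x\in A:x\equiv r \bmod p\}\big|-\frac{|A|}{p}\Big)^2 ,
\]
so this sum measures the variance of the bucket sizes. Let $\Delta(N,Q)$ be the smallest number such that
\begin{equation}\label{eq:delta}
\sum_{\text{prime }p\le Q}\ \sum_{h=1}^{p-1}|S(h/p)|^2\le \Delta(N,Q)\sum_{n=0}^{N-1}|a_n|^2
\end{equation}
for all coefficients. The main subject of this paper is the size of $\Delta(N,Q)$.

\paragraph*{Large sieve with prime moduli.}
The classical large sieve gives $\Delta(N,Q)\le N+Q^2$, and this bound makes no use of primality. There are only $\Theta(Q^2/\log Q)$ fractions in \eqref{eq:delta}, so one expects to gain a factor of $\log Q$. Wolke \cite{Wol71} came within $\log\log Q$ of this: for $N\le Q^{2-\eps}$,
\[
\Delta(N,Q)=O\Big(\frac{Q^2\log\log Q}{\eps\log Q}\Big).
\]
Jin and Xu \cite{JX24} deduced that a set $A\subseteq[N]$ has $O(|A|^2/Q+|A|\log\log Q)$ colliding pairs on average, and built their sparse convolution algorithms on this estimate.

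Elliott \cite{Ell71} conjectured that the factor $\log\log Q$ is unnecessary. The conjecture is recorded as open in \cite[Section 2.3]{JX24}. Partial results are due to Iwaniec \cite{Iwa22} and, for $N\le Q^{1+o(1)}$, to Balog, Rivat and S\'ark\"ozy \cite{BRS14}.
\begin{center}
\emph{Is $\Delta(N,Q)=O_\eps(Q^2/\log Q)$ for $N\le Q^{2-\eps}$?\\ More generally, is $\Delta(N,Q)=O(N+Q^2/\log Q)$ for all $N$?}
\end{center}
The answer to both questions is no. Our first theorem determines the order of $\Delta(N,Q)$ throughout Wolke's range. Put
\[
\lambda=\lambda(N,Q)=\log\log(16+N/Q).
\]

\begin{theorem}[Order of the large sieve constant]\label{thm:order}
There are absolute constants $c,C>0$ such that, for all sufficiently large $Q$ and all $1\le N\le Q^2$,
\[
c\,\frac{\lambda Q^2}{\log Q}\le\Delta(N,Q)\le C\,\frac{\lambda Q^2}{\log(2Q^2/N)} .
\]
In particular, $\Delta(N,Q)=\Theta_\eps(\lambda Q^2/\log Q)$ for $N\le Q^{2-\eps}$, and Wolke's bound is optimal for $Q^{1+\eps}\le N\le Q^{2-\eps}$.
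\end{theorem}

Close to $N=Q^2$, the expected gain from primality disappears altogether.

\begin{theorem}[No gain near $N=Q^2$]\label{thm:nogain}
For every integer $k\ge1$ and all $Q\ge Q_0(k)$, we have $\Delta(N,Q)\ge kN/2$ whenever $N\le Q^2/(64k)$. In particular, for every fixed $\delta>0$ and all sufficiently large $Q$,
\[
\Delta(\lfloor\delta Q^2\rfloor,Q)\ge Q^2/130 .
\]
\end{theorem}

Together, the two theorems say exactly when the conjectured bound holds.

\begin{corollary}\label{cor:iff}
The ratio $\Delta(N,Q)/(N+Q^2/\log Q)$ is bounded when $\min\{N/Q,\,Q^2/N\}$ is bounded, and it tends to infinity when $\min\{N/Q,\,Q^2/N\}$ tends to infinity.
\end{corollary}

One might try to repair the conjecture by restricting to sets, by passing to Dirichlet characters, or by discarding exceptional primes. None of these works.

\begin{theorem}[Variants]\label{thm:variants}
Let $Q$ be sufficiently large and $Q\le N\le Q^2$.
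\begin{enumerate}
\item[(a)] Theorems \ref{thm:order} and \ref{thm:nogain} remain true, with different absolute constants, if \eqref{eq:delta} is required only for $a_n\in\{0,1\}$.
\item[(b)] They also remain true if the inner sum of \eqref{eq:delta} is replaced by
$\frac{p}{p-1}\sum_{\chi}|\sum_n a_n\chi(n)|^2$, where $\chi$ ranges over the non-principal characters modulo $p$.
\item[(c)] There is a single nonzero integer sequence $a_0,\dots,a_{N-1}$ such that \emph{every} prime $p\in(Q/2,Q]$ satisfies
$\sum_{h=1}^{p-1}|S(h/p)|^2=\Omega(\lambda Q)\cdot\sum_n|a_n|^2$.
\end{enumerate}
\end{theorem}

\paragraph*{Sumsets.}
The sumset $A+B=\{a+b:a\in A,\,b\in B\}$ is the support of a sparse nonnegative convolution, and in many applications the support is all that is needed. It can be computed in $O(t\log t)$ time, where $t=|A+B|$. This was achieved with a Monte Carlo algorithm by Bringmann, Fischer and Nakos \cite{BFN21}, and with Las Vegas algorithms by Jin and Xu \cite{JX24} and by Vaughn \cite{Vau26}. The bound matches the FFT and was widely believed to be the end of the road. It is not.

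\begin{theorem}[Sumsets below $t\log t$]\label{thm:sumset}
Fix $c\ge1$. Given nonempty sets $A,B\subseteq[N]$ with $n=|A|+|B|$ and $N\le n^c$, a randomized algorithm outputs $A+B$ with probability at least $1-n^{-c}$. Its expected running time is $O\big(t(\log t)^{5/8}(\log\log t)^3\big)$, where $t=|A+B|$.
\end{theorem}

The exponent $5/8$ is that of the dense convolution circuits over $\F_2$ constructed in \cite{Che26}. Our part is only to carry this saving over to sparse inputs, which we do by combining known techniques.

\subsection{Technical overview}

\paragraph*{Fractions with prime denominators form clusters.}
The constant $\Delta(N,Q)$ is governed by the largest number of fractions $h/p$ in an interval of length $1/N$. The conjecture says that no such interval holds more than a constant times its fair share.

Fix a modulus $q$. For every prime $p\nmid q$ the equation $hq-ap=1$ has a solution, and then
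\[
\frac hp=\frac aq+\frac1{pq}.
\]
The value of $a$ modulo $q$ depends only on $p$ modulo $q$. So the primes of size about $Q$ in one residue class give fractions that all lie in an interval of length about $1/(qQ)$. The fair share of this interval is about $Q/(q\log Q)$ fractions. However, the primes occupy only $\varphi(q)$ of the $q$ classes, so some class contains about $Q/(\varphi(q)\log Q)$ of them. When $q$ is the product of the first primes, the excess $q/\varphi(q)$ has order $\log\log q$.

When $q$ is close to $Q$, a residue class has few members below $Q$. An arithmetic progression of primes then fills a constant fraction of the class, and this gives Theorem~\ref{thm:nogain}.

\paragraph*{The upper bound.}
We follow the method of \cite{Wol71}, which combines rational approximation with the Brun--Titchmarsh inequality. In that argument the factor $q/\varphi(q)$ looks like a loss, but the clusters above show that it is real. To replace $\log\log Q$ by $\lambda$, we observe that the factor cancels when $q$ is much larger than $N/Q$. In that case an interval of length $1/N$ sees many values of $v=hq-ap$, and essentially only those coprime to $q$ contribute.

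\paragraph*{Sumsets.}
Following Indyk \cite{Ind98}, we give the elements random weights from a field of characteristic two, so that no sum is lost to cancellation. Following Vaughn \cite{Vau26}, we write each integer as a vector of $O(1)$ digits. This enlarges the sumset by a constant factor and makes an exactly linear universal hash family available. We then peel off isolated terms as in \cite{BFN21,BFN22}. Each round is a constant number of dense products in characteristic two, and $O(\log\log t)$ rounds suffice.

\subsection{Further related works}
Lower bounds for expressions of large sieve type go back to Erd\H{o}s and R\'enyi \cite{ER68}. The construction behind Theorem~\ref{thm:order} is short, but we do not know of an earlier counterexample to Elliott's conjecture. On the algorithmic side, OpenAI \cite{OAI26} recently computed the discrete Fourier transform with $O(n(\log n)^{1-10^{-13}})$ exact complex operations. We do not use that result.

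\subsection{Open questions}
Our results have three limits. First, the sets in Theorem~\ref{thm:variants}(a) are dense. They show that the collision bound of \cite{JX24} cannot be improved by sharpening \eqref{eq:delta}, but they do not show that the collision bound is tight. Does every set of size at most $Q$ have $O_\eps(|A|)$ colliding pairs on average when $N\le Q^{2-\eps}$? Second, we do not determine the order of $\Delta(N,Q)$ in the whole range $N=Q^{2-o(1)}$. Third, Theorem~\ref{thm:sumset} is Monte Carlo and finds only the support of the convolution. It does not count representations, and it does not handle inputs with cancellations.

\paragraph*{Paper organization.}
Section~\ref{sec:prelim} collects the results that we cite. Section~\ref{sec:lower} proves the lower bounds. Section~\ref{sec:upper} proves the upper bound and Corollary~\ref{cor:iff}. Section~\ref{sec:sumset} proves Theorem~\ref{thm:sumset} and is independent of the two sections before it.

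\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Let $[N]=\{0,\dots,N-1\}$. The parameters $N$ and $Q$ are positive integers, $p$ denotes a prime, and $\|x\|$ is the distance from $x$ to the nearest integer. We write $\varphi$ for Euler's function and $\omega(q)$ for the number of distinct prime factors of $q$. For a polynomial $E$, its number of nonzero terms is $\|E\|_0$. Padding with zeros shows that $\Delta(N,Q)$ is nondecreasing in $N$, and the same holds for the variants in Theorem~\ref{thm:variants}(a,b).

\subsection{Machine model}
Algorithms run on the word RAM with $\Omega(\log n)$-bit words and access to random bits.

\subsection{Tools from analytic number theory}

\begin{lemma}[Large sieve; see {\cite[Theorem 7.7]{IK04}} and {\cite[Section 2.3]{JX24}}]\label{lem:ls}
Let $N\ge2$ and let $\mathcal X\subset\R/\Z$ be finite. Suppose that for every $\alpha\in\mathcal X$, at most $k$ points $\alpha'\in\mathcal X$ satisfy $\|\alpha-\alpha'\|<1/N$. Then
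$\sum_{\alpha\in\mathcal X}|S(\alpha)|^2\le2kN\sum_n|a_n|^2$.
\end{lemma}

\begin{lemma}[Brun--Titchmarsh \cite{MV73}]\label{lem:bt}
If $\gcd(b,q)=1$ and $H>q$, then every interval of length $H$ contains $O\big(H/(\varphi(q)\log(H/q))\big)$ primes congruent to $b$ modulo $q$.
\end{lemma}

The next lemma is a special case of the asymptotic formula for linear patterns of primes in convex bodies.

\begin{lemma}[Green, Tao and Ziegler \cite{GT10,GT12,GTZ12}]\label{lem:gt}
For every $k$ and all $Q\ge Q_0(k)$, there are integers $p_0\in(Q/2,3Q/4]$ and $q\in[Q/(8k),Q/(4k)]$ such that $p_0,p_0+q,\dots,p_0+(k-1)q$ are all prime.
\end{lemma}

We also use the following standard consequences of the estimates of Chebyshev and Mertens.
\begin{itemize}
\item There are $\Theta(Q/\log Q)$ primes in $(Q/2,Q]$.
\item Every $q$ satisfies $q/\varphi(q)=O(\log\log(16+q))$ and $2^{\omega(q)}=O(q^{1/4})$.
\item For $y\ge1$, the largest product $q\le y$ of an initial segment of the primes (possibly empty) satisfies $q/\varphi(q)=\Omega(\log\log(16+y))$.
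\end{itemize}

\subsection{Dense convolution over $\F_2$}
A \emph{formal convolution circuit} of length $L$ is a straight-line program of additions and multiplications whose outputs are the polynomials $\sum_{i+j=k}x_iy_j$ in the indeterminates $x_0,\dots,x_{L-1},y_0,\dots,y_{L-1}$. If its constants lie in $\F_2$, it computes convolution over every commutative $\F_2$-algebra.

\begin{lemma}[{\cite[Appendix A, Lemma 1]{Che26}}]\label{lem:chen}
For every $L\ge2$, a deterministic word RAM algorithm constructs, in $O(L\operatorname{polylog}L)$ time, a topologically ordered, division-free formal convolution circuit over $\F_2$ of length $L$ and size $O(L(\log L)^{5/8})$.
\end{lemma}

\section{Lower Bounds for the Large Sieve with Prime Moduli}\label{sec:lower}

We repeatedly use one fact. If $m$ unit complex numbers have arguments in an interval of length $\theta<\pi$, then their sum has absolute value at least $m\cos(\theta/2)$.

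\subsection{Primes in one residue class}

\begin{lemma}[Clustering]\label{lem:cluster}
Suppose that $k$ primes in $(Q/2,Q]$ lie in one reduced residue class modulo $q$, and let $N\le qQ/8$. Then:
\begin{enumerate}
\item[(i)] $\Delta(N,Q)\ge kN/2$.
\item[(ii)] If $N\ge q$, the best constant for $0/1$ coefficients is at least $kN/112$.
\item[(iii)] If $N\ge10$ and $Q\ge200$, the best constant for non-principal characters is at least $kN/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $k$ primes are congruent modulo $q$ and coprime to $q$. So there is one integer $a$, coprime to $q$, with $ap\equiv-1\pmod q$ for all of them. For each of these primes put $h_p=(ap+1)/q$. Then $h_pq-ap=1$, so $p\nmid h_p$, and $S(h_p/p)$ is one of the terms in \eqref{eq:delta}. For every $n\in[N]$,
\begin{equation}\label{eq:phase}
e\Big(\frac{nh_p}{p}\Big)=e\Big(\frac{na}{q}\Big)\,e\Big(\frac{n}{pq}\Big),
\qquad 0\le\frac{n}{pq}<\frac14 .
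\end{equation}

\emph{(i)} Take $a_n=e(-na/q)$. By \eqref{eq:phase}, the terms of $S(h_p/p)$ have arguments in $[0,\pi/2)$, so $|S(h_p/p)|\ge N/\sqrt2$. The left side of \eqref{eq:delta} is therefore at least $kN^2/2$, while $\sum_n|a_n|^2=N$.

\emph{(ii)} Take the indicator vector of $A=\{n\in[N]:(na\bmod q)<q/8\}$. Among any $q$ consecutive integers, at least $q/8$ satisfy the defining condition. Hence $|A|\ge\lfloor N/q\rfloor\, q/8\ge N/16$. By \eqref{eq:phase}, the terms of $S(h_p/p)$ have arguments in $[0,3\pi/4)$, so
\[
|S(h_p/p)|^2\ge|A|^2\cos^2(3\pi/8)\ge|A|^2/7\ge|A|\cdot N/112 .
\]
Now sum over the $k$ primes.

\emph{(iii)} Take the coefficients of (i) and fix one of the $k$ primes. Define
\[
x_r=\sum_{n\equiv r\ (\mathrm{mod}\ p)}a_n,\qquad
\mu=\frac1{p-1}\sum_{r=1}^{p-1}x_r,\qquad
W=\sum_{r=1}^{p-1}|x_r-\mu|^2 .
\]
Orthogonality of characters gives $\frac p{p-1}\sum_{\chi\ne\chi_0}|\sum_na_n\chi(n)|^2=pW$, where $\chi_0$ is the principal character. On the other hand,
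\[
S(h_p/p)=x_0-\mu+\sum_{r=1}^{p-1}(x_r-\mu)\,e(rh_p/p).
\]
We have $|x_0|+|\mu|\le N/p+1+N/(p-1)\le N/5$. By Cauchy--Schwarz, $\sqrt{pW}\ge N/\sqrt2-N/5\ge N/2$. Summing $pW\ge N^2/4$ over the $k$ primes proves the claim.
\end{proof}

\subsection{Disproof of Elliott's conjecture}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:order}]
If $N<Q$, then $\lambda=\Theta(1)$, and the vector $(1,0,\dots,0)$ gives
\[
\Delta(N,Q)\ge\sum_{p\le Q}(p-1)=\Omega(Q^2/\log Q).
\]

Now let $Q\le N\le Q^2$. Put $y=\min\{N/Q,\sqrt Q\}$, so that $y\ge\sqrt{N/Q}$. Let $q\le y$ be the largest product of an initial segment of the primes. Then
\begin{equation}\label{eq:q}
q\le\min\{N/Q,\sqrt Q\}\qquad\text{and}\qquad q/\varphi(q)=\Omega(\lambda).
\end{equation}
Every prime in $(Q/2,Q]$ exceeds $q$ and so is coprime to it. By the pigeonhole principle, some reduced class modulo $q$ contains $k=\Omega\big(Q/(\varphi(q)\log Q)\big)$ of these primes. Apply Lemma~\ref{lem:cluster}(i) with length $N_0=\lfloor qQ/8\rfloor\le N$:
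\[
\Delta(N,Q)\ge\Delta(N_0,Q)\ge\frac{kN_0}{2}
=\Omega\Big(\frac{q}{\varphi(q)}\cdot\frac{Q^2}{\log Q}\Big)
=\Omega\Big(\frac{\lambda Q^2}{\log Q}\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nogain}]
The $k$ primes given by Lemma~\ref{lem:gt} lie in $(Q/2,Q]$ and are congruent modulo $q$. They are coprime to $q$ because they exceed $q$. Since $qQ/8\ge Q^2/(64k)$, Lemma~\ref{lem:cluster}(i) gives the first claim.

For the second claim, take $k=\lceil1/(64\delta)\rceil$ and $N_0=\lfloor Q^2/(64k)\rfloor\le\lfloor\delta Q^2\rfloor$. For large $Q$ we get $\Delta(\lfloor\delta Q^2\rfloor,Q)\ge kN_0/2\ge Q^2/130$.
\end{proof}

\subsection{Variants}

\begin{proof}[Proof of Theorem~\ref{thm:variants}]
For the lower bounds in (a) and (b), repeat the two proofs above with parts (ii) and (iii) of Lemma~\ref{lem:cluster}. Every length used there is at least $\max\{q,10\}$ when $N\ge Q$ and $Q$ is large.

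The upper bounds follow from the one for $\Delta(N,Q)$, which is proved in Section~\ref{sec:upper}. This is immediate for (a). For (b), use the notation of Lemma~\ref{lem:cluster}(iii) with arbitrary coefficients, and let $\bar x$ be the mean of $x_0,\dots,x_{p-1}$. Since $\mu$ minimizes $\sum_{r\ne0}|x_r-z|^2$ over $z$, we have
\[
pW\le p\sum_{r=0}^{p-1}|x_r-\bar x|^2=\sum_{h=1}^{p-1}|S(h/p)|^2 .
\]

For (c), take $q$ as in \eqref{eq:q} and put $M=\lfloor Q/8\rfloor$. Consider the Ramanujan sum
\[
c_q(n)=\sum_{\substack{b\in[q]\\ \gcd(b,q)=1}}e(nb/q),
\]
which is an integer and has period $q$ in $n$. Let $a_n=c_q(n)$ for $n<qM$, and $a_n=0$ for $qM\le n<N$. By Parseval's identity, $\sum_{r\in[q]}c_q(r)^2=q\varphi(q)$. It follows that
\[
\sum_n|a_n|^2=Mq\varphi(q)\qquad\text{and}\qquad\sum_{r\in[q]}|c_q(r)|\le q^{3/2}.
\]

Fix any prime $p\in(Q/2,Q]$ and choose integers $h,a$ with $hq-ap=1$. Then $p\nmid h$ and $\gcd(a,q)=1$. Writing $n=qj+r$ gives
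\[
S(h/p)=\Big(\sum_{j\in[M]}e(j/p)\Big)\Big(\sum_{r\in[q]}c_q(r)\,e(ra/q)\,e\big(r/(pq)\big)\Big).
\]
The first factor has absolute value at least $M/\sqrt2$, because $j/p<1/4$. For the second factor, note that $\sum_rc_q(r)e(ra/q)=q$. Inserting the factors $e(r/(pq))$ changes this sum by at most $2\pi q^{3/2}/p$, which is at most $q/2$ since $q\le\sqrt Q$ and $Q$ is large. Therefore
\[
|S(h/p)|^2\ge\frac{q^2M^2}{8}=\frac M8\cdot\frac q{\varphi(q)}\sum_n|a_n|^2=\Omega(\lambda Q)\sum_n|a_n|^2 .\qedhere
\]
\end{proof}

The proof of (c) uses only that $p$ is coprime to $q$. The same loss therefore occurs for every family of moduli in $(Q/2,Q]$ that have no prime factor below $\log Q$, however sparse the family is.

\section{The Matching Upper Bound}\label{sec:upper}

\begin{lemma}[Counting fractions in a short interval]\label{lem:count}
Let $Q\le N\le Q^2$ and $K=Q^2/N$. For every $\alpha\in\R$, the number of pairs $(h,p)$ with $p\le Q$ prime, $p\nmid h$ and $|h/p-\alpha|<1/N$ is $O(\lambda K/\log(2K))$.
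\end{lemma}

\begin{proof}
By Dirichlet's theorem, there are coprime integers $a$ and $1\le q\le\sqrt N$ such that $\beta=q\alpha-a$ satisfies $|\beta|\le1/\sqrt N$. Define
\[
\gamma=\max\{|\beta|,\,q/N\},\qquad V=2Q\gamma,\qquad H=\frac{2Qq}{N\gamma}.
\]
Since $q/N\le\gamma\le1/\sqrt N$, we have
\begin{equation}\label{eq:params}
V\le2\sqrt K,\qquad \frac Hq=\frac{4K}{V}\ge2\sqrt K,\qquad q\le V\cdot\frac NQ .
\end{equation}

To each counted pair attach the integer $v=hq-ap$. The pair is determined by $v$ and $p$. From $v=p\beta+pq(h/p-\alpha)$ we obtain
\[
|v-p\beta|\le Qq/N\qquad\text{and}\qquad|v|\le V .
\]
For fixed $v$, the prime $p$ lies in an interval of length $H$. If $\gamma=|\beta|$, this follows from the first inequality. Otherwise $H=2Q$, and it follows from $p\le Q$.

\paragraph*{Pairs with $v=0$ or $\gcd(v,q)>1$.}
If $v=0$, then $h/p=a/q$, and there is at most one such pair. Now let $v\ne0$ and $g=\gcd(v,q)>1$. Then $g$ divides $ap$ and is coprime to $a$, so $g=p$. Hence $p\le|v|\le V$. Each prime belongs to at most two counted pairs, because $p\le N$. By \eqref{eq:params}, these cases contribute $O(\sqrt K)$ pairs in total.

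\paragraph*{The remaining pairs.}
Let $\nu$ be the number of integers $v$ with $1\le|v|\le V$ and $\gcd(v,q)=1$. For each of them, the congruence $ap\equiv-v\pmod q$ puts $p$ in a reduced class modulo $q$. By Lemma~\ref{lem:bt} and \eqref{eq:params}, the number of remaining pairs is
\begin{equation}\label{eq:main}
O\Big(\nu\cdot\frac{H}{\varphi(q)\log(H/q)}\Big)
=O\Big(\frac{\nu q}{V\varphi(q)}\cdot\frac{K}{\log(2K)}\Big).
\end{equation}
It remains to show that $\nu q/\varphi(q)=O(\lambda V)$. There are two cases.
\begin{itemize}
\item Suppose $V\le N/Q$. Then $q\le(N/Q)^2$ by \eqref{eq:params}, so $q/\varphi(q)=O(\lambda)$. The trivial bound $\nu\le2V$ suffices.
\item Suppose $V>N/Q$. Then $q\le V^2$ by \eqref{eq:params}. Inclusion--exclusion gives $\nu\le2V\varphi(q)/q+2^{\omega(q)+1}$. Hence $\nu q/\varphi(q)\le2V+O(\sqrt q)=O(V)$.
\end{itemize}
So \eqref{eq:main} is $O(\lambda K/\log(2K))$. This also absorbs the $O(\sqrt K)$ pairs counted earlier.
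\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:order}]
For $Q\le N\le Q^2$, Lemmas \ref{lem:ls} and \ref{lem:count} give $\Delta(N,Q)=O(N\lambda K/\log(2K))$, which is the stated bound. For $N<Q$, use $\Delta(N,Q)\le\Delta(Q,Q)=O(Q^2/\log Q)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
If $N=O(Q)$, Theorem~\ref{thm:order} gives $\Delta(N,Q)=O(Q^2/\log Q)$. If $N=\Omega(Q^2)$, the classical bound gives $\Delta(N,Q)=O(N)$.

Suppose instead that $N/Q$ and $Q^2/N$ both tend to infinity. Then so do $Q$ and $\lambda$. Theorem~\ref{thm:order} shows that $\Delta(N,Q)/(Q^2/\log Q)\to\infty$. Theorem~\ref{thm:nogain}, applied with each fixed $k$, shows that $\Delta(N,Q)/N\to\infty$.
\end{proof}

\section{Sumsets in $o(t\log t)$ Time}\label{sec:sumset}

In this section we prove Theorem~\ref{thm:sumset}. We may assume that $n$ is large. Since $n/2\le t\le n^2$, we have $\log n=\Theta(\log t)$.

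\subsection{Dense products}

Let $\mathbb K=\F_{2^s}$, where $s=\lceil(c+3)\log_2n\rceil$. An irreducible polynomial defining $\mathbb K$ can be found in $s^{O(1)}$ time \cite{Sho90}. Cut field elements into $O(1)$ chunks of $\sigma=\lfloor\frac1{10}\log_2n\rfloor$ bits. After $o(n)$ time spent on tables for these chunks, an addition or multiplication in $\mathbb K$ takes $O(1)$ time. Any $m\ge n$ nonzero elements can be inverted in $O(m)$ total time, by forming their prefix products and inverting only the last product.

\begin{lemma}\label{lem:dense}
For $n\le m\le n^{O(1)}$, two polynomials in $\mathbb K[x]$ of degree less than $m$ can be multiplied in deterministic time $O(m(\log n)^{5/8}(\log\log n)^2)$.
\end{lemma}

\begin{proof}
By Kronecker substitution, and $O(m)$ table look-ups to reduce the resulting coefficients, it suffices to multiply two polynomials in $\F_2[y]$ of degree less than $2sm$.

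Let $O(L\log^{c_0}L)$ be the construction time in Lemma~\ref{lem:chen}, with $c_0\ge1$. Cut both polynomials into $L=\lceil2sm/b\rceil$ blocks of $b=\sigma\lceil\log^{c_0}n\rceil$ bits. The circuit of length $L$ can then be constructed in $O(m)$ time. Evaluate it on the blocks over the ring $\F_2[y]/(y^{2b})$. The true outputs have degree less than $2b$, so they are obtained exactly. Adding them with the appropriate shifts gives the product.

It remains to bound the cost of a gate. View a ring element as a polynomial with $O(b/\sigma)=\operatorname{polylog}n$ coefficients of $\sigma$ bits each. Embed these coefficients in $\F_2[y]/(y^{2\sigma})$, where arithmetic takes $O(1)$ time with tables of size $O(n^{0.4})$. The Cantor--Kaltofen algorithm \cite{CK91} then multiplies two ring elements in $O((b/\sigma)(\log\log n)^2)$ time, and additions are cheaper. There are $O(L(\log n)^{5/8})$ gates, and $Lb/\sigma=O(m)$.
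\end{proof}

\subsection{The algorithm}

\paragraph*{Preparation.}
Let $\beta=\lceil n^{1/10}\rceil$ and $d=\lceil10c\rceil$, so that $\beta^d\ge N$. Let $X,Y\subseteq[\beta]^d$ be the sets of base-$\beta$ digit vectors of $A$ and $B$. The linear map $\operatorname{val}(u)=\sum_{i=1}^du_i\beta^{i-1}$ sends $X+Y$ onto $A+B$. An integer has at most $2^d$ preimages in $[2\beta]^d$, because each coordinate is determined modulo $\beta$ by the integer and the earlier coordinates. Hence $|X+Y|\le2^dt$.

Choose independent uniform weights $f_u,g_v\in\mathbb K$, and define polynomials in $z=(z_1,\dots,z_d)$ by
\[
F=\sum_{u\in X}f_uz^u,\qquad G=\sum_{v\in Y}g_vz^v .
\]
For each $w\in X+Y$, the coefficient of $z^w$ in $FG$ is a nonzero quadratic polynomial in the weights. By the Schwartz--Zippel lemma and a union bound, the support of $FG$ equals $X+Y$, except with probability at most $2n^2/|\mathbb K|$. So it suffices to compute $FG$.

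Finally, find $\eta\in\mathbb K^*$ of multiplicative order at least $2\beta$. At most $4\beta^2$ elements have smaller order, so exhaustive search takes $o(n)$ time. Store the powers $\eta^j$ for $j\in[2\beta]$. Also store the map $\eta^j\mapsto j$ in a trie of constant depth indexed by chunks, which takes $o(n)$ time and space.

\paragraph*{Recovery round.}
We maintain an approximation $P$ to $FG$ as a list of terms with exponents in $[2\beta]^d$. A round with a prime $m\ge n$ proceeds as follows.
\begin{enumerate}
\item Choose $\tau\in\Z_m^d$ uniformly at random. Let $\Phi_0\colon\mathbb K[z]\to\mathbb K[x]/(x^m-1)$ be the ring homomorphism with $z_j\mapsto x^{\tau_j}$ for all $j$. For $1\le i\le d$, define $\Phi_i$ in the same way, except that $z_i\mapsto\eta x^{\tau_i}$.
\item For $0\le i\le d$, compute $Z_i=\Phi_i(F)\Phi_i(G)-\Phi_i(P)$ using Lemma~\ref{lem:dense}.
\item For each $r\in[m]$ with $Z_0[r]\ne0$, test whether there is $u\in[2\beta]^d$ with $Z_i[r]/Z_0[r]=\eta^{u_i}$ for all $1\le i\le d$. If there is, append the term $Z_0[r]z^u$ to $P$.
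\end{enumerate}

\begin{lemma}\label{lem:round}
Let $E$ and $E'$ be the values of $FG-P$ before and after a round. Then the expectation of $\|E'\|_0$ is at most $\frac32\|E\|_0^2/m$.
\end{lemma}

\begin{proof}
We have $Z_i=\Phi_i(E)$, and a term of $E$ with exponent $u$ lands in the bucket $\langle\tau,u\rangle\bmod m$. Since $m>2\beta$ is prime, two distinct exponents share a bucket with probability $1/m$. So the expected number of terms that are not alone in their bucket is at most $\|E\|_0^2/m$.

A term that is alone in its bucket is appended to $P$ exactly, and it cancels. An empty bucket appends nothing. A bucket with at least two terms leaves those terms in place and appends at most one further term. Thus $\|E'\|_0$ is at most $3/2$ times the number of terms that are not alone.
\end{proof}

An \emph{attempt} with the prime $m$ starts from $P=0$ and runs $J$ rounds. Here $J=O(\log\log m)$ is the first index with $\rho_J<1/m$, where $\rho_j=2^{-8\cdot1.5^j}$.

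\begin{lemma}\label{lem:attempt}
For $n\le m\le n^{O(1)}$, an attempt takes $O(m(\log n)^{5/8}(\log\log n)^3)$ time. If $m\ge2^{d+8}t$, it ends with $P=FG$ with probability at least $7/8$.
\end{lemma}

\begin{proof}
The list $P$ never has more than $Jm$ terms. So each round costs $O(Jm)$ time plus $d+1$ dense products, which gives the time bound.

If $m\ge2^{d+8}t$, then initially $\|E\|_0\le2^dt\le\rho_0m$. Suppose that $\|E\|_0\le\rho_jm$ after $j$ rounds. By Lemma~\ref{lem:round} and Markov's inequality, the next round ends with $\|E'\|_0>\rho_{j+1}m$ with probability at most
\[
\tfrac32\rho_j^2/\rho_{j+1}=\tfrac32\rho_j^{1/2}.
\]
These probabilities sum to $\frac32(2^{-4}+2^{-6}+2^{-9}+\cdots)<1/8$. If none of these events occurs, the attempt ends with $\|E\|_0\le\rho_Jm<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sumset}]
For $j=0,1,2,\dots$, find a prime $m\in[2^jn,2^{j+1}n]$ and run an attempt. After each attempt, choose a uniform point $\xi\in\mathbb K^d$ and test whether $F(\xi)G(\xi)=P(\xi)$. With tables of the powers of the coordinates of $\xi$, the test takes $O(Jm)$ time. When a test passes, merge equal exponents in $P$ by radix sort, and output the values $\operatorname{val}(u)$ of the exponents with nonzero coefficient, removing duplicates. If $m$ reaches $n^2$, compute $A+B$ directly in $O(n^2)$ time instead.

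A correct $P$ always passes the test. An incorrect $P$ passes with probability at most $2d\beta/|\mathbb K|$, and there are $O(\log n)$ tests. So the total error probability is $O(n^2/|\mathbb K|)\le n^{-c}$.

The attempts up to the first one with $m\ge2^{d+8}t$ have total length $O(t)$. By Lemma~\ref{lem:attempt}, the $i$-th attempt after that one is reached with probability at most $8^{-i}$, and it has $m=O(2^it)$. The expected total length is therefore $O(t)$, and Lemma~\ref{lem:attempt} gives the stated running time.
\end{proof}

\begin{thebibliography}{GTZ12}

\bibitem[BRS14]{BRS14} A.~Balog, J.~Rivat and A.~S\'ark\"ozy. On arithmetic properties of sumsets. \emph{Acta Math. Hungar.}, 144, 2014.

\bibitem[BFN21]{BFN21} K.~Bringmann, N.~Fischer and V.~Nakos. Sparse nonnegative convolution is equivalent to dense nonnegative convolution. In \emph{STOC}, 2021. arXiv:2105.05984.

\bibitem[BFN22]{BFN22} K.~Bringmann, N.~Fischer and V.~Nakos. Deterministic and Las Vegas algorithms for sparse nonnegative convolution. In \emph{SODA}, 2022. arXiv:2107.07625.

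\bibitem[CK91]{CK91} D.~G. Cantor and E.~Kaltofen. On fast multiplication of polynomials over arbitrary algebras. \emph{Acta Inform.}, 28, 1991.

\bibitem[Che26]{Che26} X.~Chen. Enumerating the first $k$ primes in deterministic $O(k)$ time. arXiv:2612.05929, 2026.

\bibitem[Ell71]{Ell71} P.~D.~T.~A. Elliott. On inequalities of large sieve type. \emph{Acta Arith.}, 18, 1971.

\bibitem[ER68]{ER68} P.~Erd\H{o}s and A.~R\'enyi. Some remarks on the large sieve of Yu.~V. Linnik. \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.}, 11, 1968.

\bibitem[GT10]{GT10} B.~Green and T.~Tao. Linear equations in primes. \emph{Ann. of Math.}, 171, 2010.

\bibitem[GT12]{GT12} B.~Green and T.~Tao. The M\"obius function is strongly orthogonal to nilsequences. \emph{Ann. of Math.}, 175, 2012.

\bibitem[GTZ12]{GTZ12} B.~Green, T.~Tao and T.~Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. \emph{Ann. of Math.}, 176, 2012.

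\bibitem[Ind98]{Ind98} P.~Indyk. Faster algorithms for string matching problems: matching the convolution bound. In \emph{FOCS}, 1998.

\bibitem[Iwa22]{Iwa22} H.~Iwaniec. The large sieve with prime moduli. \emph{Rev. Mat. Iberoam.}, 38, 2022.

\bibitem[IK04]{IK04} H.~Iwaniec and E.~Kowalski. \emph{Analytic Number Theory}. American Mathematical Society, 2004.

\bibitem[JX24]{JX24} C.~Jin and Y.~Xu. Shaving logs via large sieve inequality: faster algorithms for sparse convolution and more. In \emph{STOC}, 2024. arXiv:2403.20326.

\bibitem[MV73]{MV73} H.~L. Montgomery and R.~C. Vaughan. The large sieve. \emph{Mathematika}, 20, 1973.

\bibitem[OAI26]{OAI26} OpenAI. An explicit power saving for the exact discrete Fourier transform. Preprint, github.com/openai/math, September 2026.

\bibitem[Sho90]{Sho90} V.~Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.}, 54, 1990.

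\bibitem[Vau26]{Vau26} T.~Vaughn. A simple Las Vegas algorithm for sparse nonnegative convolution. arXiv:2608.16123, 2026.

\bibitem[Wol71]{Wol71} D.~Wolke. On the large sieve with primes. \emph{Acta Math. Acad. Sci. Hungar.}, 22, 1971.

\end{thebibliography}

\end{document}
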